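\documentclass[10pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\nb}{\overline{\nabla}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\K}{\mathsf K}
\newcommand{\bX}{\mathbf X}
\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\BB}{\mathbb B}
\newcommand{\Et}{\widetilde E}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}

\begin{document}
\title[Nonlinear Richtmyer--Meshkov Instability]{Nonlinear Richtmyer--Meshkov Instability and the Long-Time Behavior of Multi-Dimensional Shock--Vortex Sheet--Shock Configurations}
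\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the full compressible Euler equations of ideal gases in any dimension $d\ge2$, we prove the nonlinear Richtmyer--Meshkov instability in the case of a reflected shock. A planar shock of arbitrary strength hits an analytic periodic interface of small amplitude $a$. We show that the flow keeps the pattern \emph{shock wave--vortex sheet--shock wave} up to time $\delta/a$, with $\delta$ independent of $a$, and we determine the growth of the interface on this interval. Outside a proper analytic set of parameters, the amplitude of the interface reaches a size independent of $a$. The same holds for corrugated Riemann data that generate two shocks. The main ingredient is an energy estimate in analytic norms whose constants do not grow with time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A planar jump in a gas is resolved by shock fronts, rarefaction waves and contact discontinuities. The multi-dimensional theory asks whether such a pattern survives when the jump is corrugated. Single waves were treated by Majda \cite{Majda}, Alinhac \cite{Alinhac} and Coulombel--Secchi \cite{CS}. Patterns of several waves were treated by Harabetian \cite{Harabetian}, Chen--Li \cite{ChenLi}, Luo--Yu \cite{LuoYu} and Jia--Luo \cite{JiaLuo}. These theorems are local in time: either the time is short, or it is fixed first and the perturbation is then taken small.

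The best known physical property of such patterns lies beyond that range. When a shock crosses a corrugated interface between two gases, it leaves a Riemann pattern behind. Richtmyer \cite{Richtmyer} predicted in 1960 that a ripple of wave number $k$ and amplitude $a$ then grows linearly in time, with the approximate speed
\begin{equation}\label{eq:Richtmyer}
|k|\,a\,u_*\,\frac{\rho_+-\rho_-}{\rho_++\rho_-}.
\end{equation}
Here $u_*$ is the velocity given to the interface and $\rho_\pm$ are the densities on its two sides. Meshkov \cite{Meshkov} observed the growth in a shock tube. The effect is a basic source of mixing in inertial confinement fusion and in supernovae \cite{Brouillette}. To turn it into an instability theorem for the Euler equations, one must follow the solution for a time of order $1/a$. As far as we know, this has not been done.

We do this here when the reflected wave is a shock. There are three obstacles. First, the interface is a vortex sheet with a small slip, so it is Kelvin--Helmholtz unstable. We therefore work with analytic functions, and their radius of analyticity must stay bounded below for a time $1/a$. Second, sound is reflected repeatedly between the interface and the shocks. An estimate that loses a fixed factor on each dyadic time interval gives a power of $t$, which is too much. Third, the interface eventually has a slope independent of $a$, so its effect on sound waves is not a small forcing term.

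Our results allow any dimension, any shock strength and two different adiabatic exponents. They do not cover a reflected rarefaction wave, and they do not describe the later roll-up of the interface.

\subsection{The Euler system and the background solution}
We write $T$ for time and $(X,y)\in\mathbb R\times\mathbb T^{d-1}$ for position, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. The density $\varrho$, velocity $\mathbf u$ and pressure $P$ satisfy
\begin{equation}\label{eq:Euler}
\partial_T\varrho+\operatorname{div}(\varrho\mathbf u)=0,\qquad
\partial_T(\varrho\mathbf u)+\operatorname{div}(\varrho\mathbf u\otimes\mathbf u+PI)=0,\qquad
\partial_T\mathcal E+\operatorname{div}((\mathcal E+P)\mathbf u)=0,
\end{equation}
with $\mathcal E=\frac12\varrho|\mathbf u|^2+P/(\gamma-1)$. The constant $\gamma>1$ may differ on the two sides of a contact discontinuity. Across a contact the pressure is continuous, and the surface moves with the normal velocity of both gases.

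The background solution is a planar Riemann solution with two shocks and no tangential velocity. We use the frame in which its contact is at $X=0$. On side $j\in\{+,-\}$, the gas between the contact and the shock is at rest. It has exponent $\gamma_j$, density $\rho_j$, pressure $P_*$ and sound speed $c_j$. We put $\kappa_j=\rho_jc_j^2=\gamma_jP_*$. Let $\mu_j\in(0,1)$ be the inverse square of the upstream Mach number of the shock. The background solutions are parametrized by $(\gamma_\pm,\rho_\pm,P_*,\mu_\pm)$, which ranges over a connected open set.

We usually drop the index $j$. Define
\begin{equation}\label{eq:constants}
s^2=\frac{\gamma-1+2\mu}{2\gamma-(\gamma-1)\mu},\quad R=\frac{\gamma+1}{\gamma-1+2\mu},\quad U=s(R-1),\quad A=\frac{\gamma+1}{4s},\quad B=\frac{1+\mu}{2s},
\end{equation}
with $s>0$. By the Rankine--Hugoniot conditions, the shock is at $X=jcsT$. The \emph{outer state} beyond it has density $\rho/R$, velocity $-jcU$ and pressure $P_j=P_*-\kappa sU$. A direct computation gives $s<1$ and
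\begin{equation}\label{eq:algebra}
UA=\tfrac12R(1-\mu),\qquad 1-s^2=Rs^2(1-\mu)\ge\tfrac12(1-\mu),\qquad s^2-\mu=\frac{(\gamma-1)(1-\mu)^2}{2\gamma-(\gamma-1)\mu}>0.
\end{equation}

\subsection{Assumptions on the initial data}
Fix a background solution and two real-analytic functions $\tau,\xi$ on $\mathbb T^{d-1}$. For small $a>0$ let
\[
\mathbf S_*=\{T=a\tau(y),\ X=a\xi(y)\}.
\]
\begin{definition}\label{def:config}
An \emph{$S$--$V$--$S$ solution issuing from $\mathbf S_*$} is a piecewise real-analytic entropy solution of \eqref{eq:Euler}, defined for $T\ge a\tau(y)$ up to some time, with the following structure. It has two shock fronts and, between them, a contact discontinuity $X=\eta(T,y)$. All three start from $\mathbf S_*$. Beyond the shocks it equals the two outer states.
\end{definition}

\subsubsection{The corrugated Riemann problem}
The choice $\tau=0$ is the Cauchy problem in which the two outer states are separated at $T=0$ by the surface $X=a\xi(y)$.

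\subsubsection{The Richtmyer--Meshkov problem}\label{sss:RM}
Two gases $(\varrho_1,\gamma_1)$ and $(\varrho_2,\gamma_2)$ are at rest at pressure $P_0$. They occupy $X<ah(y)$ and $X>ah(y)$, where $h$ is real-analytic. A planar shock $X=\omega T$ arrives through the first gas, with pressure $P_1>P_0$ and velocity $u_1$ behind it. We assume
\begin{equation}\label{eq:reflect}
\varrho_2\big((\gamma_2+1)P_1+(\gamma_2-1)P_0\big)>\varrho_1\big((\gamma_1+1)P_1+(\gamma_1-1)P_0\big).
\end{equation}
This says that a shock to pressure $P_1$ would give the second gas a velocity less than $u_1$. It is therefore the condition for the reflected wave to be a shock. If $\gamma_1=\gamma_2$, it reads $\varrho_2>\varrho_1$.

For $a=0$ the collision produces a background solution, whose contact moves with a velocity $u_*\in(0,u_1)$. Its parameters depend analytically on the data. For $a>0$ the shock meets the interface at $T=ah(y)/\omega$, and before that the flow is piecewise constant. In the frame of the contact, the rest of the flow is an $S$--$V$--$S$ solution with
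\begin{equation}\label{eq:RMdata}
\tau=h/\omega,\qquad \xi=(1-u_*/\omega)h.
\end{equation}

\medskip
\noindent{\bf (Rough statement of the main result)}\ \ The $S$--$V$--$S$ solution exists up to time $\delta/a$, and its shocks stay flat up to slopes $O(a)$. In both problems, for generic parameters, a non-flat interface grows like $aT$ until it reaches a size independent of $a$.

\subsection{Previous works}\

\textbf{Local structural stability.} Shock fronts were constructed by Majda \cite{Majda}. For gas dynamics, Blokhin obtained the basic estimate from energy integrals for derivatives of the pressure; see \cite{BT}. Rarefaction waves were constructed by Alinhac \cite{Alinhac}, and without loss of derivatives by Luo--Yu \cite{LuoYu}. Jia--Luo \cite{JiaLuo} allowed vorticity and combined rarefaction waves with a shock or with a supersonic vortex sheet \cite{CS}; see also \cite{ChenLi}. Their theorems hold on any fixed time interval for small enough perturbations. Our starting point was the question of how small the perturbation must be when the interval is long. The closest existence result is that of Harabetian \cite{Harabetian}, who solved the piecewise analytic Riemann problem for a short time.

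\textbf{Unstable interfaces.} Analytic incompressible vortex sheets exist locally in time \cite{SSBF}. Nonlinear Rayleigh--Taylor instability of smooth incompressible profiles was proved by Hwang--Guo \cite{HG}, and ill-posedness of the compressible two-fluid problem by Guo--Tice \cite{GT}. Those instabilities come from exponentially growing modes of a steady state. The growth considered here is only linear.

\textbf{Linear Richtmyer--Meshkov theory.} The linearized problem is well understood in the physics literature. Fraley \cite{Fraley} and Wouchuk \cite{Wouchuk} computed the asymptotic growth rate from functional equations for Laplace transforms. The rate agrees with \eqref{eq:Richtmyer} for weak shocks. It vanishes for special parameters, a phenomenon called freeze-out \cite{Fraley,Mikaelian}, so an exceptional set is to be expected in any instability theorem. Section \ref{sec:rate} follows these works, and we claim no novelty for the linear growth rate. The hyperbolic coordinates used below go back to \cite{Zaidel,BK}.

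\subsection{The geometry of the two wedges}

\subsubsection{The equations in a fixed domain}
On side $j$ put $p=(P-P_*)/\kappa$ and $(u,\tilde v)=(j\mathbf u^X,\mathbf u^y)/c$. Define $S$ by $\varrho=\rho(1+\gamma p)^{1/\gamma}e^{-S}$. Write $\nabla=c\nabla_y$, $\Delta=\nabla\cdot\nabla$ and $\nb=(\partial_x,\nabla)$. We parametrize the region between the contact and the shock by
\[
T=t+a\tau(y),\qquad X=jc\big(x+sa\tau(y)+\zeta(t,x,y)\big),\qquad 0\le x\le st.
\]
Let $F=\nb\zeta$, $J=1+\zeta_x$ and $b=a\nabla\tau$, and set
\[
w=\frac{u-\tilde v\cdot(\nabla\zeta+sb)}{1-\tilde v\cdot b},\qquad v=J\tilde v,\qquad W=(w,v),\qquad V=(p,W,S).
\]
The surface $x=0$ moves with the gas exactly when $\zeta_t=w$ on it. We fix the parametrization by requiring
\begin{equation}\label{eq:gauge}
\zeta_t=e^{-x}w .
\end{equation}
The physical derivatives in $T$, $jX/c$ and $y/c$ become, respectively,
\[
\partial_T=\partial_t-\zeta_tJ^{-1}\partial_x,\qquad J^{-1}\partial_x,\qquad \nabla-b\,\partial_T-(\nabla\zeta+sb)J^{-1}\partial_x .
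\]
Let $\mathbb A=\left(\begin{smallmatrix}J&\nabla\zeta^{\top}\\0&I\end{smallmatrix}\right)$ and $\fg=J^{-1}\mathbb A^{\top}\mathbb A$. Then $(u,\tilde v)=J^{-1}\mathbb AW+O(|b||V|)$. Multiply the pressure equation by $J$ and the velocity equation by $\fg^{-1}\mathbb A^\top$, and eliminate $\zeta_t$ and $F_t$ by \eqref{eq:gauge}. The Euler equations become
\begin{equation}\label{eq:system}
Jp_t+\nb\cdot W=\cR,\qquad W_t+\fg^{-1}\nb p=\cR,\qquad S_t=\cR,\qquad F_t=\nb(e^{-x}w).
\end{equation}
Here and below, $\cR$ denotes a finite sum of products
\begin{equation}\label{eq:classR}
H(V,F,b,e^{-x})\cdot(\text{an entry of }V,\ b\text{ or }\nabla b)\cdot(\text{an entry of }V,\ \partial V\text{ or }V\otimes\nb F),
\end{equation}
where $H$ is analytic and $\partial$ is a first derivative in $(t,x,y)$. Note that $\cR=O(a^2)$ when $V=O(a)$, even if $F$ is only bounded.

The conditions at the contact are
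\begin{equation}\label{eq:contact}
\kappa_+p_+=\kappa_-p_-,\qquad c_+w_++c_-w_-=0\qquad\text{on }x=0.
\end{equation}

Let $\phi(t,y)=\zeta(t,st,y)$. The Rankine--Hugoniot conditions express the state behind the shock as an analytic function of $(\phi_t,\nabla\phi-b\phi_t)$. To linearize them, use units in which $\rho=c=1$, and let $m$ be the mass flux, with background value $s$. The pressure jump is $mU$, and $m^2\,d(1/\varrho)/dP=-\mu$ on the Hugoniot curve. So the variations of $U$ and $m$ are $Bp$ and $(1-\mu)p/(2U)$. The shock speed varies by $R$ times the latter, and the velocity jump is normal to the front. By the implicit function theorem, the exact conditions are
\begin{equation}\label{eq:shock}
\begin{gathered}
\phi_t=Ap+\cQ,\qquad v=-U\nabla\phi+\cQ,\qquad w=Bp+\cQ,\qquad S=A_1p+\cQ,\\
F=\big((\phi_t-e^{-x}w)/s,\ \nabla\phi\big)\qquad\text{on }x=st.
\end{gathered}
\end{equation}
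Here $A_1$ is a constant, and $\cQ$ denotes an analytic function of $(V,b,e^{-x})$ that is $O((|V|+|b|)|V|)$. Finally, the fronts start from $\mathbf S_*$ if
\begin{equation}\label{eq:corner}
\phi_j(0,y)=a\phi_j^0,\qquad \phi^0_j=j\xi/c_j-s_j\tau .
\end{equation}
An analytic solution of \eqref{eq:gauge}--\eqref{eq:corner} with $(V,F)$ small gives an $S$--$V$--$S$ solution. Indeed $J>0$, the two sides describe the same interface by \eqref{eq:contact} and \eqref{eq:corner}, and the shocks remain compressive.

\subsubsection{Hyperbolic coordinates and the wave equation for the pressure}
Put
\[
t=r\cosh\theta,\qquad x=r\sinh\theta,\qquad 0\le\theta\le\theta_s,\qquad \tanh\theta_s=s .
\]
Let $\vartheta=\sinh\theta$, $e_1=r^{-1}\partial_\theta$ and $\partial_\perp=r^{-1}\partial_\vartheta$. Then
\begin{equation}\label{eq:frames}
e_1=\cosh\theta\,\partial_\perp,\qquad \partial_\perp=\partial_x+\tanh\theta\,\partial_t,\qquad \partial_t=\cosh\theta\,(\partial_r-\vartheta\partial_\perp).
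\end{equation}
We write $\cG$ for a finite sum of terms $H(\vartheta)\cR$ and $H(F,\vartheta)\partial p$, where $H$ is analytic and $H(0,\vartheta)=0$ in the second case. Thus
\begin{equation}\label{eq:flat}
p_t+\nb\cdot W=\cG,\qquad W_t+\nb p=\cG.
\end{equation}

Let $D=(\pi,\psi,g)=(p_r,e_1p,\nabla p)$. By \eqref{eq:system}, the space-time vector field $(Jp_t-\cR,W_t)=(Jp_t-\cR,-\fg^{-1}\nb p+\cR)$ is divergence free. In the frame $(\partial_r,e_1,\nabla)$ this reads
\begin{equation}\label{eq:wave}
(\partial_r+r^{-1})(\pi+G^0)-e_1(\psi-G^1)-\nabla\cdot(g-G^y)=0,\qquad G=\BB D+H(\vartheta)\cR.
\end{equation}
The matrix $\BB=\BB(F,\vartheta)$ is symmetric and vanishes for $F=0$. Since $\psi-G^1=-w_t$ at $\theta=0$,
\begin{equation}\label{eq:wavecontact}
\kappa_+p_+=\kappa_-p_-,\qquad \textstyle\sum_jc_j(\psi_j-G^1_j)=0\qquad\text{on }\theta=0 .
\end{equation}

\subsubsection{Reformulation of the shock conditions}
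Let $\mathsf e_0,\mathsf e_1$ be the constant vector fields in $(t,x)$ that equal $\partial_r,e_1$ on the shock. By \eqref{eq:algebra}, the roots $\alpha_1,\alpha_2$ of $\alpha^2-2s\alpha+\mu=0$ are positive and distinct. Put $L_i=\mathsf e_1+\alpha_i\mathsf e_0$.

\begin{lemma}
On the shock,
\begin{align}
\psi+B\pi-U\sinh\theta_s\,\Delta\phi&=\cG+\partial\cQ,\label{eq:S1}\\
\partial_r(\psi+B\pi)-\tfrac1{2s}\Delta p&=\partial\cG+\partial^2\cQ,\label{eq:S2}\\
L_1L_2\,p&=\partial\cG+\partial^2\cQ.\label{eq:S3}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:flat}, $(\partial_t+s\partial_x)w=-(p_x+sp_t)-s\nabla\cdot v+\cG$. Insert \eqref{eq:shock} and multiply by $\cosh\theta_s$ to get \eqref{eq:S1}. Next apply $\partial_r$. We have $\phi_r=\cosh\theta_s(Ap+\cQ)$, and $sUA/(1-s^2)=1/(2s)$ by \eqref{eq:algebra}. This gives \eqref{eq:S2}. Finally $\Delta p=(\mathsf e_0^2-\mathsf e_1^2)p+\partial\cG$ and $2sB=1+\mu$. So $2s$ times the left side of \eqref{eq:S2} is $(\mathsf e_1^2+2s\,\mathsf e_0\mathsf e_1+\mu\,\mathsf e_0^2)p+\partial\cG$.
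\end{proof}

\subsubsection{The slow part of the velocity}
Let $\Phi(t,x,y)=\int_{x/s}^tp(t',x,y)\,dt'$, $M=\fg W$ and $Y=M+\nb\Phi$. Since $\fg_tW$ is of type $\cR$,
\begin{equation}\label{eq:Y}
M_t+\nb p=\cR,\qquad Y_t=\cR .
\end{equation}
On the shock, $\Phi=0$ and $Y=M-(p/s,0)$. On the contact, $\kappa_+\Phi_+=\kappa_-\Phi_-$. The field $Y$ carries the vorticity, both in the bulk and on the sheet.

\section{Main theorems}

\subsection{The norms}
Section \ref{sec:local} constructs the solution for $r\le r_0$, with $r_0>0$ independent of $a$. Let $r\ge r_0$. An integral sign without limits means integration over the slice $\{r=\mathrm{const}\}$ with the measure $r\,d\theta\,dy$, and $\|\cdot\|$ is the corresponding $L^2$ norm. On the shock we use
\[
|f|_\Sigma^2=\int_{r_0}^r\int_{\mathbb T^{d-1}}|f(r',\theta_s,y)|^2\,dy\,dr' .
\]
All norms are summed over the two sides, and $\sup$ means the supremum over $[r_0,r]$.

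For $\alpha=(n,i,\beta)$ put $\partial^\alpha=r^{-i}\partial_r^n\partial_\vartheta^i\partial_y^\beta$ and $\lambda^\alpha=\lambda^{2i+|\beta|}$, where $\lambda\in(0,1)$ is a small constant. Define
\[
\|f\|_N=\max_{|\alpha|\le N}\lambda^\alpha\|\partial^\alpha f\|,\qquad |f|_N=\max_{|\alpha|\le N}\lambda^\alpha|\partial^\alpha f|_\Sigma,\qquad \tn f_N=\sup\|f\|_N+|f|_N,
\]
and
\[
E_N(r)=\tn{(V,Y)}_N+|F|_N,\qquad E^F_N(r)=\sup\|F\|_N .
\]

\subsection{The a priori energy estimate}
\begin{theorem}[A priori estimate]\label{thm:apriori}
There are positive constants $\lambda,\delta,a_0,C$ with the following property. Let $0<a\le a_0$ and $r_0\le r_*\le\delta/a$. Suppose that the solution of Proposition \ref{prop:local} extends real-analytically to $\{r\le r_*\}$. Then
\begin{equation}\label{eq:apriori}
E_N(r)+r^{-1}E_N^F(r)\le a\,C^{N+1}N!\qquad\text{for all }N\ge0,\ r_0\le r\le r_* .
\end{equation}
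\end{theorem}

\subsection{Existence up to time $\delta/a$ and growth of the interface}
We write $\bar f$ for the mean of $f$ in $y$, and $|\nabla_y|$ for the Fourier multiplier $|k|$.

\begin{theorem}\label{thm:main}
Fix $d\ge2$, a background solution and real-analytic $\tau,\xi$. There are $\delta,a_0,C>0$ such that the following holds for $0<a\le a_0$.
\begin{enumerate}
\item There is an $S$--$V$--$S$ solution issuing from $\mathbf S_*$ and defined up to $T=\delta/a$. Between the interface and the shock on side $j$, we have $|\varrho-\rho_j|+|\mathbf u|+|P-P_*|\le Ca$. The speeds and slopes of the shocks differ from those of the background by at most $Ca$.
\item For every $m$ and $1\le T\le\delta/a$,
\begin{equation}\label{eq:growth}
\big\|\eta(T)-\bar\eta(T)-aT\,|\nabla_y|(\Gamma_1\xi+\Gamma_2\tau)\big\|_{C^m(\mathbb T^{d-1})}\le C_m(a+a^2T^2)+\epsilon_m(a)\,aT,
\end{equation}
where $\epsilon_m(a)\to0$ as $a\to0$.
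\item The numbers $\Gamma_1,\Gamma_2$ depend only on the background, and are real-analytic functions of its parameters. If $\varepsilon=\max_j(1-\mu_j)\to0$ and the other parameters stay in a compact set, then
\begin{equation}\label{eq:weak}
\Gamma_1=\frac{\rho_+c_+U_++\rho_-c_-U_-}{\rho_++\rho_-}+O(\varepsilon^3),\qquad \Gamma_2=\frac{P_+-P_-}{\rho_++\rho_-}+O(\varepsilon^3).
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Applications to the Richtmyer--Meshkov and Riemann problems}
\begin{theorem}[Nonlinear Richtmyer--Meshkov instability]\label{thm:RM}
In the setting of Section \ref{sss:RM}, let $\Gamma=(1-u_*/\omega)\Gamma_1+\Gamma_2/\omega$. Then \eqref{eq:growth} holds with $\Gamma h$ in place of $\Gamma_1\xi+\Gamma_2\tau$. Moreover:
\begin{enumerate}
\item If $\Gamma\ne0$ and $h$ is not constant, there are $c_1,\delta_1,T_1>0$ independent of $a$ such that, for all small $a$,
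\begin{equation}\label{eq:instab}
\max_y\eta(T,y)-\min_y\eta(T,y)\ge c_1aT\qquad\text{for }T_1\le T\le\delta_1/a .
\end{equation}
In particular, the oscillation of the interface reaches $c_1\delta_1$, however small $a$ is.
\item As $P_1\to P_0$ subject to \eqref{eq:reflect}, with the other data fixed, Richtmyer's formula holds:
\[
\Gamma=\frac{\rho_+-\rho_-}{\rho_++\rho_-}\,u_*+O\big((P_1-P_0)^2\big).
\]
\item Fix $\gamma_1,\gamma_2,\varrho_1,P_0$. In the set of $(P_1,\varrho_2)$ with $P_1>P_0$ and \eqref{eq:reflect}, the zeros of $\Gamma$ form a proper analytic subset. In particular they form a closed set of measure zero.
\end{enumerate}
\end{theorem}

\begin{theorem}[Instability of two-shock Riemann solutions]\label{thm:Riemann}
We have $\Gamma_1>0$ when both shocks are weak, and $\Gamma_1\ne0$ outside a proper analytic set of background solutions. If $\Gamma_1\neq0$, then \eqref{eq:instab} holds for the corrugated Riemann problem with any non-constant analytic $\xi$.
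\end{theorem}

Thus the planar pattern is structurally stable under analytic corrugation for times $T\ll1/a$, and for generic parameters this time scale is sharp.

\subsection{Ideas of the proof}
\begin{itemize}
\item \textbf{A dissipative energy at the shock.} By \eqref{eq:S3}, both $L_1p$ and $L_2p$ satisfy strictly dissipative boundary conditions. Using derivatives of the pressure in this way is Blokhin's idea \cite{BT}, and the factorization has the form of Higdon's absorbing conditions \cite{Higdon}. These two energies are not conserved at the contact, whereas the energy of $p_r$ is.
\item \textbf{Gluing the energies without growth.} Weights depending on $\theta$ create errors of size $1/r$, which is not integrable. We choose the weights so that the errors linear in $e_1$-derivatives cancel. The remaining errors are quadratic in $e_1$-derivatives. Commuting with $\partial_r^n$ produces a damping of size $n/r$ in these derivatives, because the wedge expands. For large $n$ it absorbs the errors. This resembles the use of the red-shift in \cite{DR}.
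\item \textbf{Commuting first with time derivatives.} The slope $F$ is not $O(a)$, but $F_r$, $F/r$ and $\theta F$ are. So $\partial_r$ has small commutators, while $\partial_y$ does not. We recover the other derivatives by elliptic estimates, as in the low Mach number limit \cite{Schochet}. Their traces come from a Morawetz-type identity in a layer of width $\sqrt r/N$ at the shock.
\item \textbf{Majorants.} Every term that loses a derivative has a factor $a$ or $r^{-3/2}$. A Cauchy--Kovalevskaya argument then closes for $r\le\delta/a$.
\end{itemize}

\subsection{Remark on constants}
Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, do not depend on $a$, $r$ or $N$. Constants $C_0$ do not depend on $\lambda$ either. We first fix an integer $N_0\ge2d+2$ in Proposition \ref{prop:top}, depending only on the background and $d$. We then fix $\lambda$, then $\delta$, and then $a_0$.

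\section{The existence of the solution near $\mathbf S_*$}\label{sec:local}

The following result is in the spirit of \cite{Harabetian}. We give a direct proof with Nagumo's norms \cite{Nagumo}, which covers strong shocks and $\tau\ne0$.

\begin{proposition}\label{prop:local}
There are $r_0>0$ and a complex neighborhood of the truncated wedges $\{r\le r_0\}$ on which, for all small $a$, problem \eqref{eq:gauge}--\eqref{eq:corner} has a holomorphic solution. It is real for real arguments, depends holomorphically on $a$, and satisfies $(V,F)=O(a)$.
\end{proposition}
\begin{proof}
Let $\tau,\xi$ be holomorphic near $\{|\operatorname{Im}y|\le\nu\}$, where $\nu\le1$. Replace $(t,x)$ by $(\varepsilon t,\varepsilon x)$, so that the linear terms with $y$-derivatives in \eqref{eq:system} acquire a factor $\varepsilon$. On each side, work in the complex domain where
\[
\mathsf d=\nu-|\operatorname{Im}y|-|x|/s-|t-x/s|
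\]
is positive. Put $\|f\|_*=\sup\mathsf d^{1/2}|f|$ and $\|f\|_{**}=\sup|f|+\|\partial f\|_*$, with suprema over this domain. The second norm is an algebra norm.

\emph{Integration along characteristics.} We use the four segments
\[
(t,x)\to(t-x,0),\qquad (t,x)\to\tfrac{t+x}{1+s}(1,s),\qquad (t,x)\to(x/s,x),\qquad (t,st)\to(0,0).
\]
By the triangle inequality, $\mathsf d$ increases between the ends of each segment by at least the modulus of the change in $t$. By concavity, the same is true between its initial point and any other of its points. Cauchy's estimate gives $|\partial f|\lesssim\mathsf d^{-3/2}\|f\|_*$. Since $\int_0^\infty(\mathsf d+\varsigma)^{-3/2}d\varsigma=2\mathsf d^{-1/2}$, integration along each segment is bounded from $\|\cdot\|_*$ to $\|\cdot\|_{**}$. Evaluation at the endpoint is bounded in $\|\cdot\|_{**}$.

\emph{The one-dimensional acoustic problem.} Consider $p_t+w_x=f_0$ and $w_t+p_x=f_1$, with \eqref{eq:contact} and with $w-Bp=f_2$ on the shocks. Condition \eqref{eq:contact} has the form $(p_j+w_j)_j=\mathcal S\,(p_j-w_j)_j$. It implies $\sum\kappa_jc_jp_jw_j=0$, so $\mathcal S$ is an isometry for the weights $\kappa_jc_j$. Following the characteristics, we find that $z_j(t)=(p_j-w_j)(t,0)$ satisfies $z=\mathcal Az+(\text{known terms})$, where
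\begin{equation}\label{eq:reflection}
(\mathcal Az)_j(t)=\varpi_j\,(\mathcal Sz)_j(\ell_jt),\qquad \varpi_j=\frac{1-B_j}{1+B_j},\qquad \ell_j=\frac{1-s_j}{1+s_j}.
\end{equation}
Let $\varpi=\max|\varpi_j|<1$ and $\ell=\max\ell_j<1$. On the $n$-th Taylor coefficient, $\mathcal A$ acts as a matrix of norm at most $\varpi\ell^n$. By Cauchy's estimate, $\mathcal A^k$ has norm $\lesssim\varpi^k$ on bounded holomorphic functions in any disc centered at $0$. The same bound holds for first derivatives. So $\sum_k\mathcal A^k$ converges for $\|\cdot\|_{**}$, and the acoustic problem has a solution with $\|(p,w)\|_{**}\lesssim\|(f_0,f_1)\|_*+\|f_2\|_{**}$.

\emph{The iteration.} Given $(V,F)$, first compute a new $\nabla\phi$ as $a\nabla\phi^0+\varepsilon\int_0^t\nabla(Ap+\cQ)\,dt'$. Next compute $(p,w)$ from the acoustic problem, with all other terms as sources. Finally compute $v$, $S$ and $F$ by integrating \eqref{eq:system} from their values \eqref{eq:shock}, using the new $p,w,\nabla\phi$ in the linear terms. This map sends $0$ to $O(a)$. Its Lipschitz constant is $O(\varepsilon+|a|+\|(V,F)\|_{**})$. For small fixed $\varepsilon$ and small $a$, it is a contraction on a ball of radius $O(a)$.

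Define $\phi$ by \eqref{eq:shock} and \eqref{eq:corner}, and then $\zeta$ by \eqref{eq:gauge}. The fields $F$ and $\nb\zeta$ solve the same transport equation with the same values on the shock, so they agree. The remaining claims hold for each iterate, and hence for the limit.
\end{proof}

\section{Preparations for the energy estimate}

In Sections 4--6 we consider a solution as in Theorem \ref{thm:apriori}.

\subsection{Calculus of majorants}
For power series in $\sigma$, the symbol $\ll$ means inequality of all coefficients. We write $\K$ for a series $C/(1-C\sigma)$, where $C$ may increase from line to line. For a nondecreasing sequence $A_N\ge0$ put
\[
[A]=\sum_{n\ge0}A_{n+N_0}\frac{\sigma^n}{n!},\qquad A'_N=\sum_{k=1}^NC^k\frac{N!}{(N-k)!}A_{N-k},\qquad \widetilde A_N=A_N+A_N'.
\]
This constant $C$ may also be increased finitely many times. Note that $A_N'=CN\widetilde A_{N-1}$, and that $\partial_\sigma[A]$ is the series of the shifted sequence $A_{N+1}$. We write $\|f\|_N'$ and $\|f\|_N^\sim$ for these operations applied to $\|f\|_N$. Set
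\[
\bX=[E],\qquad \bF=[E^F],\qquad \bZ=a+\bX+\bF .
\]
Until Section \ref{sec:closing} we make the bootstrap assumption that the constant term $\bZ|_{\sigma=0}$ is small.

\begin{lemma}\label{lem:calculus}
\begin{enumerate}
\item $[A']\ll\K(\sigma[A]+A_{N_0-1})$, and hence $[\widetilde A]\ll\K[A]$.
\item If $H$ is an analytic function of $\vartheta$ or of $y$, or if $H=e^{-x}$ or $xe^{-x}$, then $\|Hf\|_N\lesssim\|f\|_N^\sim$. Also $\|r^{\pm1}f\|_N\lesssim r^{\pm1}\|f\|_N^\sim$.
\item We have $\lambda^\alpha\|[\partial^\alpha,L]f\|\lesssim r^{-1}\|f\|_N'$ in two cases: $L$ is an analytic function of $\vartheta$ and $|\alpha|\le N$; or $L\in\{\partial_r,\partial_\perp,e_1\}$ and $|\alpha|\le N-1$.
\item $[\|f_1f_2\|]\ll C[\|f_1\|][\|f_2\|]$. The same holds for $\tn\cdot$, and with $N_0-1$ in place of $N_0$.
\end{enumerate}
Parts (2) and (3) also hold for traces, with the powers of $r$ inside the integral.
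\end{lemma}
\begin{proof}
(1) Let $N=n+N_0$. For $k\le n$ we have $\frac{N!}{(N-k)!\,n!}\le\frac{(1+k)^{N_0}}{(n-k)!}$, so these terms contribute $\K\sigma[A]$. For $k>n$ we have $A_{N-k}\le A_{N_0-1}$ and $\frac{N!}{(N-k)!\,n!}\le N^{N_0}$.

(2), (3) Each $H$ is holomorphic and bounded on polydiscs of radii $c'$, $c'/r$, $c'$ in $(r,\vartheta,y)$, for a fixed $c'>0$. Hence $|\partial^\alpha H|\le C^{|\alpha|+1}|\alpha|!$. For a function of $\vartheta$ or a power of $r$, any differentiation gains a factor $r^{-1}$. Now use the Leibniz rule and $\sum_{|\alpha'|=k}\binom\alpha{\alpha'}=\binom{|\alpha|}k$. The commutator with $\partial_r$ is $(i/r)\partial^\alpha$, where $\alpha=(n,i,\beta)$.

(4) Split a derivative of order at most $n+N_0$ into one of order at most $n$ and one of order at most $N_0$. One factor receives at most $N_0/2$ derivatives of the second group. Bound that factor in $L^\infty$ by the Sobolev inequality on the slice, which is uniform for $r\ge r_0$. This gives
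\begin{equation}\label{eq:Leibniz}
\|f_1f_2\|_{n+N_0}\lesssim\sum_k\binom nk\|f_1\|_{k+N_0}\|f_2\|_{n-k+N_0}.
\end{equation}
The argument for traces is the same.
\end{proof}

\subsection{The transport equation and the control of $F$}
\begin{lemma}\label{lem:transport}
For every $f$,
\[
\sup\|f\|_N\lesssim\|f(r_0)\|_N+|f|_N+\int_{r_0}^r\|f_t\|_N^\sim\,dr' .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:frames}, $(r\partial_r-\vartheta\partial_\vartheta+n)\partial^\alpha f=\partial^\alpha(rf_t/\cosh\theta)$ for $\alpha=(n,i,\beta)$. Multiply by $\partial^\alpha f$ and integrate in $d\vartheta\,dy$. The term with $n$ has a good sign, and the only boundary term is at the shock.
\end{proof}
By Proposition \ref{prop:local}, the norms of order $N+1$ at $r=r_0$ have majorant $\ll a\K$. Applying the lemma to $F$ gives
\begin{equation}\label{eq:Fineq}
\bF\ll\K\Big(a+\bX+\int_{r_0}^r(\bX+\bX_\sigma)\,dr'\Big).
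\end{equation}
Apply it also to $xF$, for which $(xF)_t=x\nb(e^{-x}w)$ and $|xF|_N\lesssim r\Et_N$. Since $E_N$ is nondecreasing in $r$, we obtain
\begin{equation}\label{eq:Fslow}
r^{-1}\bF+[\|\vartheta F\|]+[\|F_r\|_{\,\cdot-1}]\ll\K(a+\bX+\bX_\sigma).
\end{equation}
The last term refers to the sequence $\|F_r\|_{N-1}$. Its bound follows from the other two, since $F_r=F_t/\cosh\theta+\partial_\perp(\vartheta F)-F/r$.

\subsection{The nonlinear terms}
Summing over the finitely many expressions $\cR,\cG,\cQ$ that occur, put
\begin{align*}
\fn_N&=\tn\cG_{N-1}+\tn\cQ_N+\tn{(\fg-I)W}_N+E^F_{N_0}E_N,\\
\fm_N&=\|\cR\|_N+\|\vartheta\cG\|_N+r^{-1}\|\cG\|_N+\max_{k\le N}\|[\partial_r^k,\BB]D\|+\big(\|\BB_r\|_{L^\infty}+r^{-1}\|\BB\|_{L^\infty}\big)E_N .
\end{align*}
The terms in $\fn$ lose no derivative. Those in $\fm$ may lose one, but they will be of size $a^2$.

\begin{lemma}\label{lem:nonlinear}
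$\displaystyle [\fn]\ll\frac{\K\bZ\bX}{1-\K\bZ}$ and $\displaystyle [\fm]\ll\frac{\K(a+\bX+\bX_\sigma)(\bX+\bX_\sigma+\bX\bF_\sigma)}{1-\K\bZ}$.
\end{lemma}
\begin{proof}
Expand the analytic functions in powers of $(V,F)$ and use Lemma \ref{lem:calculus}(2),(4). This produces the factor $\K/(1-\K\bZ)$. Each term of $\fn$ contains a factor $V$ or $\partial V$, and another factor $V$, $F$, $b$ or $\nabla b$. Derivatives occur only in $\cG$, which is measured at order $N-1$. This proves the first bound.

The bound for $\|\cR\|_N$ follows from \eqref{eq:classR}. In $\vartheta\cG$ and $r^{-1}\cG$, attach the weight to the factor $F$ and use \eqref{eq:Fslow}. In the commutator, $\BB$ is differentiated at least once in $r$. So the proof of \eqref{eq:Leibniz} bounds it by $\sum_k\binom nk\|\BB_r\|_{k+N_0-1}\|D\|_{n-k+N_0}$. As $\BB_r=\partial_F\BB\cdot F_r$, estimate \eqref{eq:Fslow} applies to this sum and to the last term of $\fm$.
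\end{proof}

\subsection{Negligible terms}
Put
\[
\mathbf E=a+\sigma\bX+[\fn]+\int_{r_0}^r\big(r'^{-3/2}(\bX+\sigma\bX_\sigma)+[\fm]\big)\,dr' .
\]
A sequence $A_N(r)\ge0$, nondecreasing in $N$ and $r$, is called \emph{negligible} if
\begin{equation}\label{eq:negl}
[A]\ll\varepsilon\K\bX+\K_\varepsilon\mathbf E\qquad\text{for every }\varepsilon\in(0,1),
\end{equation}
where $\K$ does not depend on $\varepsilon$. We write $o_N$ for such a sequence. The aim of Section \ref{sec:energy} is to prove $E_N\le o_N$.

Let $E^\flat_N$ be defined like $E_N$, but with each $\partial^\alpha f(r')$ multiplied by $r'^{-1/2}$.

\begin{lemma}\label{lem:negl}
The norms of order $N+1$ at $r_0$ are negligible, and so are
\[
\fn_N,\qquad (E^\flat)'_N,\qquad \int_{r_0}^r\widetilde\fm_N\,dr',\qquad \int_{r_0}^r r'^{-3/2}(N+1)\Et_N\,dr' .
\]
If $A$ is negligible, so are $\widetilde A$ and $(\Et A)^{1/2}$.
\end{lemma}
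\begin{proof}
For the last claim use $(\Et A)^{1/2}\le\varepsilon\Et+A/\varepsilon$, together with \eqref{eq:negl} for $\varepsilon^2$. All other claims follow from Lemma \ref{lem:calculus}(1), once we show that
\[
E^\flat_{N_0-1}\le\varepsilon E_{N_0}+C_\varepsilon\Big(a+\int_{r_0}^rr'^{-3/2}E_{N_0}\,dr'\Big).
\]
The range $r'\ge r_\varepsilon$ contributes at most $r_\varepsilon^{-1/2}E_{N_0}$. On the bounded range $r'\le r_\varepsilon$, integrate derivatives of order $N_0$ in $r$ from $r_0$, both in the interior and on the shock. This range contributes at most $C_\varepsilon\big(a+(\int_{r_0}^{\min(r,r_\varepsilon)}E_{N_0}^2\,dr')^{1/2}\big)$. Young's inequality finishes the proof.
\end{proof}
In particular, the commutators in Lemma \ref{lem:calculus}(3), applied to the unknowns in $E_N$, are negligible. We use this without further comment.

In an energy identity, we call a term \emph{harmless} if its integral in $r$ is bounded by $\Et_No_N$, and hence by the square of a negligible sequence. Terms bounded by $r^{-3/2}N\Et_N^2$ or by $\Et_N\widetilde\fm_N$ are harmless. So are $r$-derivatives of quantities bounded by $\Et_No_N$.

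\subsection{An elliptic estimate}
\begin{lemma}\label{lem:elliptic}
Let $\partial_z^2q_j+\Delta q_j=f_j$ on $[0,z_j]\times\mathbb T^{d-1}$, where the $z_j$ are bounded below by a positive constant. Suppose that $\kappa_+q_+=\kappa_-q_-$ and $\sum_jc_j(\partial_zq_j+h_j)=0$ at $z=0$. Then
\[
\|\nabla(\partial_z,\nabla)q\|_{L^2}\le C_0\Big(\|f\|_{L^2}+\|(\partial_z,\nabla)h\|_{L^2}+\textstyle\sum_j\big\||\nabla|^{3/2}q_j(z_j,\cdot)\big\|_{L^2}\Big).
\]
\end{lemma}
\begin{proof}
Fix a Fourier mode $k\ne0$. Subtracting $q_j(z_j)\sinh(c_j|k|z)/\sinh(c_j|k|z_j)$, we may assume that $q_j(z_j)=0$. Multiply by $\kappa_jc_j|k|^2$ times the conjugate of $q_j$, integrate, and sum over $j$. Bound the term at $z=0$ by applying $|k||\chi(0)|^2\le C_0(\|\partial_z\chi\|_{L^2}^2+|k|^2\|\chi\|_{L^2}^2)$ to $\chi=h_j$ and $\chi=|k|q_j$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

Throughout this section $N\ge N_0$. A subscript $n$ on a function means $\partial_r^n$ at fixed $\theta$. For instance, $\psi_n=\partial_r^n(e_1p)$.

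\subsection{The fundamental energy identity}
\begin{lemma}\label{lem:identity}
Let $q_{rr}+r^{-1}q_r-e_1^2q-\Delta q=f$, and in this lemma let $D=(\pi,\psi,g)=(q_r,e_1q,\nabla q)$. Put $\hat\pi_n=\pi_n+(n+\frac12)q_n/r$ and $f^{(n)}=r^{-1}\partial_r^n(rf)$. For a smooth weight $m(\theta)$,
\begin{equation}\label{eq:identity}
\begin{aligned}
&\frac d{dr}\int m\Big(\tfrac12|D_n|^2+\tfrac nrg_n\cdot g_{n-1}+\tfrac{n+1/2}rq_n\pi_n\Big)+\frac{2n+1}r\int m\psi_n^2+\frac1r\int m'\pi_n\psi_n\\
&\qquad=\int_{\mathbb T^{d-1}}m\hat\pi_n\psi_n\,dy\,\Big|_{0}^{\theta_s}+\int m\hat\pi_nf^{(n)}+O\Big(\frac{(n+1)^2}{r^2}\|D_n\|\big(\|q_n\|+\|D_{n-1}\|\big)\Big),
\end{aligned}
\end{equation}
where $m'=dm/d\theta$ and $D_{-1}=0$.
\end{lemma}
\begin{proof}
Apply $\partial_r^n$ to $\partial_r(r\pi)=\partial_\theta\psi+r\nabla\cdot g+rf$ and to $\partial_\theta q=r\psi$. We obtain
\begin{equation}\label{eq:commuted}
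\begin{gathered}
\partial_r\pi_n=e_1\psi_n+\nabla\cdot g_n-\tfrac{n+1}r\pi_n+\tfrac nr\nabla\cdot g_{n-1}+f^{(n)},\\
e_1q_n=\psi_n+\tfrac nr\psi_{n-1},\qquad \partial_r\psi_n=e_1\pi_n-\tfrac{n+1}r\psi_n,\qquad \partial_rg_n=\nabla\pi_n .
\end{gathered}
\end{equation}
The measure in $r^{-1}\int$ does not depend on $r$. Hence
\[
\frac nr\int m\pi_n\nabla\cdot g_{n-1}=-\frac d{dr}\Big(\frac nr\int mg_n\cdot g_{n-1}\Big)+\frac nr\int m|g_n|^2 .
\]
It follows that
\begin{align*}
\frac d{dr}\int m\Big(\tfrac12|D_n|^2+\tfrac nrg_n\cdot g_{n-1}\Big)={}&-\frac{n+1/2}r\int m(\pi_n^2+\psi_n^2-|g_n|^2)-\frac1r\int m'\pi_n\psi_n\\
&+\int_{\mathbb T^{d-1}}m\pi_n\psi_n\,dy\,\Big|_0^{\theta_s}+\int m\pi_nf^{(n)} .
\end{align*}
Multiplying the first equation of \eqref{eq:commuted} by $mq_n/r$ gives
\[
\frac d{dr}\Big(\frac1r\int mq_n\pi_n\Big)=\frac1r\int m(\pi_n^2-\psi_n^2-|g_n|^2+q_nf^{(n)})+\frac1r\int_{\mathbb T^{d-1}}mq_n\psi_n\,dy\,\Big|_0^{\theta_s},
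\]
up to $O\big((n+1)r^{-2}\|D_n\|(\|q_n\|+\|D_{n-1}\|)\big)$. Add $n+\frac12$ times this identity to the previous one.
\end{proof}

We apply \eqref{eq:identity} when $D_n$ contains at most $N$ derivatives of $p$. Then $q_n$ and $D_{n-1}$ contain at most $N-1$. Since $N\Et_{N-1}\lesssim E'_N$, the error term is harmless. The two corrections under $d/dr$, and the contribution of $\hat\pi_n-\pi_n$ at the shock, are bounded using $(E^\flat)'_N$. They are harmless too.

\begin{lemma}\label{lem:source}
For $q=p$ and $n\le N-1$, up to harmless terms,
\[
\int m\hat\pi_nf^{(n)}=-\int_{\mathbb T^{d-1}}m\hat\pi_nG_n^1\,dy\,\Big|_0^{\theta_s}.
\]
Consequently the terms at the contact cancel when \eqref{eq:identity} is multiplied by $\kappa_jc_j/m_j(0)$ and summed over $j$.
\end{lemma}
\begin{proof}
By \eqref{eq:wave},
\[
-f^{(n)}=G^0_{n+1}+e_1G^1_n+\nabla\cdot G^y_n+\tfrac{n+1}rG_n^0+\tfrac nr\nabla\cdot G^y_{n-1}.
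\]
Integrate the second and third terms by parts. By \eqref{eq:commuted}, $(e_1,\nabla)\hat\pi_n=(\psi_{n+1},g_{n+1})+O_{L^2}(N\Et_N/r)$. Every term with an explicit factor $1/r$ is bounded by $\Et_Nr^{-1}\|G\|^\sim_N\lesssim\Et_N\widetilde\fm_N$. Apart from the boundary term, there remains the integral of $m$ times
\begin{align*}
-\pi_nG^0_{n+1}+\psi_{n+1}G_n^1+g_{n+1}\cdot G^y_n={}&\partial_r\big(D_n\cdot G_n-\pi_nG_n^0-\tfrac12D_n\cdot\BB D_n\big)\\
&-D_n\cdot(G_{n+1}-\BB D_{n+1})+\tfrac12D_n\cdot\BB_rD_n .
\end{align*}
Here we used the symmetry of $\BB$. The expression under $\partial_r$ has integral $O(\Et_N\fn_N)$. The other terms, and the one from differentiating the measure, are $O(\Et_N\widetilde\fm_N)$. The last claim follows from \eqref{eq:wavecontact}.
\end{proof}

\subsection{Higher energy estimate for the time derivatives of the pressure}
\begin{proposition}\label{prop:top}
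If $N_0$ is large enough, then $\sup\|D_{N-1}\|+|(\pi_{N-1},\psi_{N-1})|_\Sigma\le o_N$.
\end{proposition}
\begin{proof}
Let $n=N-2$ and $p^i=L_ip=\sa_i(\theta)\pi+\sbb_i(\theta)\psi$. The matrix $(\sa_i,\sbb_i)_{i=1,2}$ is invertible for all $\theta$, because $\alpha_1\ne\alpha_2$. Let $D^i=(\pi^i,\psi^i,g^i)$ be the derivatives of $p^i$, and let $\chi=\partial_r^n(e_1\psi)$. Then
\begin{equation}\label{eq:components}
\pi^i_n=\sa_i\pi_{n+1}+\sbb_i\psi_{n+1},\quad g^i_n=\sa_ig_{n+1}+\sbb_i\nabla\psi_n,\quad \psi_n^i=\sa_i\psi_{n+1}+\sbb_i\chi+O_{L^2}(\Et_N/r).
\end{equation}
Define
\[
m(\theta)=\int_\theta^{\theta_s}2\theta'(\sa_1^2+\sa_2^2)\,d\theta' .
\]
Then $m(\theta_s)=0$, and $m+\theta^2$ is bounded below by a positive constant. We add three instances of \eqref{eq:identity}: one for $p$, with index $n+1$ and weight $m$, and one for each $p^i$, with index $n$ and weight $\theta^2$. We multiply the sum by $\kappa_jc_j/m_j(0)$ and add the two sides. By \eqref{eq:components}, the total energy controls $\|D_{n+1}\|^2$.

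\emph{Sources and the contact.} For $p$ we use Lemma \ref{lem:source}. The constant field $L_i$ commutes with the flat wave operator, so the source for $p^i$ is $\partial^2\cG$. It is harmless because $\|\theta\,\partial^2\cG\|^\sim_{N-2}\lesssim\widetilde\fm_N$. The weight $\theta^2$ vanishes at the contact.

\emph{The shock.} The weight $m$ vanishes there. By \eqref{eq:S3}, $|\psi^i_n+\alpha_{3-i}\pi_n^i|_\Sigma\le o_N$. Up to harmless terms, the boundary integrand is therefore $-\theta_s^2\sum_i\alpha_{3-i}(\pi^i_n)^2$. This controls $|(\pi_{n+1},\psi_{n+1})|_\Sigma^2$.

\emph{The derivatives of the weights.} By \eqref{eq:components} and the choice of $m$, the products $\pi_{n+1}\psi_{n+1}$ cancel. Up to harmless terms, what remains is
\begin{equation}\label{eq:cross}
\frac1r\int2\theta\sum_i\Big(\sa_i\sbb_i(\pi_{n+1}\chi+\psi_{n+1}^2)+\sbb_i^2\psi_{n+1}\chi\Big).
\end{equation}
Let $H=2\theta\sum\sa_i\sbb_i$, so that $H(0)=0$. We have $\chi=e_1\psi_n+O_{L^2}(\Et_N/r)$. Integrate by parts in $\theta$, use \eqref{eq:commuted}, and then integrate by parts in $r$. Modulo harmless terms,
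\[
\frac1r\int H\pi_{n+1}\chi\equiv-\frac1r\int H\psi_n\,\partial_r\psi_{n+1}\equiv\frac1r\int H\psi_{n+1}^2 .
\]
The boundary terms are harmless because they contain $\psi_n/r$, which is of order $N-1$. Hence \eqref{eq:cross} is at most $C_0r^{-1}\int(\psi_{n+1}^2+\theta^2\chi^2)$ in absolute value, up to harmless terms. Here $C_0$ depends only on the background.

\emph{The damping.} By \eqref{eq:components}, the damping terms in \eqref{eq:identity} are at least
\[
\frac{2N_0-3}r\int\Big(m\psi_{n+1}^2+\theta^2\sum_i(\psi_n^i)^2\Big)\ge\frac{2N_0-3}{C_0r}\int(\psi_{n+1}^2+\theta^2\chi^2)-Cr^{-3}\Et_N^2 .
\]
Fix $N_0$ so large that this absorbs \eqref{eq:cross}, and integrate in $r$.
\end{proof}

\subsection{Tangential derivatives of the pressure}
\begin{proposition}\label{prop:tangential}
If $\lambda$ is small enough, then $\lambda^\alpha\big(\sup\|\partial^\alpha p\|+|\partial^\alpha p|_\Sigma\big)\le o_N$ for all $\alpha=(n,i,\beta)$ with $|\alpha|=N$ and $i\le1$.
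\end{proposition}
\begin{proof}
For $0\le l\le N-1$ put
\[
I_l=\max_{|\beta|=l}\sup\|\partial_y^\beta D_{N-1-l}\|,\qquad T_l=\max_{|\beta|=l}|\partial_y^\beta(\pi,\psi)_{N-1-l}|_\Sigma .
\]
Fix $l\ge1$ and $|\beta|=l-1$. Write $\mathrm{err}$ for any quantity bounded by $\lambda^{-l}o_N$, uniformly in $l$ and $\beta$.

\emph{Step 1: the interior.} Let $q=\partial_y^\beta p_{N-1-l}$. By \eqref{eq:wave}, $\|e_1^2q+\Delta q\|\le C_0I_{l-1}+\mathrm{err}$. By \eqref{eq:wavecontact}, Lemma \ref{lem:elliptic} applies in the variable $z=r\theta$, with $h=-r^{-1}\partial_r^{N-1-l}\partial_y^\beta(rG^1)$. The contribution of $h$ is $\mathrm{err}$. On the shock,
\[
\big\||\nabla|^{3/2}q(r,\theta_s)\big\|_{L^2}^2\le\mathrm{err}^2+2|\Delta q|_\Sigma|\nabla q_r|_\Sigma .
\]
Here $|\nabla q_r|_\Sigma\le C_0T_l$, and $|\Delta q|_\Sigma\le C_0T_{l-1}+\mathrm{err}$ by \eqref{eq:S2}. Also $\|\nabla q_r\|\le C_0I_{l-1}$. Hence
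\begin{equation}\label{eq:Il}
I_l\le C_0I_{l-1}+C_0\big((T_{l-1}+\mathrm{err})T_l\big)^{1/2}+\mathrm{err}.
\end{equation}

\emph{Step 2: the traces.} Now let $q=\partial_y^\beta p^i_{N-1-l}$ with $i=1,2$. It contains $N-1$ derivatives of $p$. Commuting the wave equation gives
\[
q_{rr}-e_1^2q-\Delta q=f_1+f_2,\qquad \lambda^l\|\theta f_1\|\lesssim\widetilde\fm_N,\qquad \lambda^l\|f_2\|\lesssim N\Et_N/r .
\]
Let $H(z)=(1-z)_+^4$ and $\mathsf l=\theta_s\sqrt{r_0r}/(2N)$. Put $h=H(r(\theta_s-\theta)/\mathsf l)$, which is supported in $\theta\ge\theta_s/2$, and $h_1=e_1h=|H'|/\mathsf l$. We multiply the equation by $\mathcal M=he_1q+\frac12h_1q$ and integrate by parts:
\begin{align*}
\frac d{dr}\int q_r\mathcal M+\int h_1(e_1q)^2={}&\frac12\int_{\theta=\theta_s}\big(q_r^2+(e_1q)^2-|\nabla q|^2+h_1q\,e_1q\big)\,dy+\int(f_1+f_2)\mathcal M\\
&-\frac12\int(e_1h_1)\,q\,e_1q+O\Big(\frac1r\int|q_r|\big(|H'||e_1q|+|q|/\mathsf l\big)\Big).
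\end{align*}
On $z\ge0$ we have $H^2+H'^2+H''^2\lesssim|H'|$. So the terms in the second line, together with $\int f_2\mathcal M$, are bounded by
\[
\int h_1(e_1q)^2+C\big(\mathsf l^{-3}\|q\|^2+\mathsf l\|f_2\|^2+\mathsf lr^{-2}\|q_r\|^2\big).
\]
Since $\lambda^lN\|q\|\lesssim\Et_N$, the bracket is $O(\lambda^{-2l}r^{-3/2}N\Et_N^2)$. The term with $f_1$ is $O(\lambda^{-2l}\Et_N\widetilde\fm_N)$. The norms $\|q/\mathsf l\|$ and $|q/\mathsf l|_\Sigma$ are $O(\lambda^{-l}(E^\flat)'_N)$. Integrating in $r$, we get
\[
|\nabla q|_\Sigma\le C_0\big(|q_r|_\Sigma+|e_1q|_\Sigma+\sup\|q_r\|+\sup\|e_1q\|\big)+\mathrm{err}.
\]
By \eqref{eq:S3}, the two traces on the right are at most $C_0T_{l-1}+\mathrm{err}$. By \eqref{eq:wave}, which expresses $e_1\psi$, the two interior norms are at most $C_0(I_{l-1}+I_l)+\mathrm{err}$. Using both values of $i$,
\begin{equation}\label{eq:Tl}
T_l\le C_0(T_{l-1}+I_{l-1}+I_l)+\mathrm{err}.
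\end{equation}

\emph{Step 3.} By \eqref{eq:Il}, \eqref{eq:Tl} and Young's inequality,
\[
\lambda^l(I_l+T_l)\le C_0\lambda\cdot\lambda^{l-1}(I_{l-1}+T_{l-1})+o_N .
\]
Take $C_0\lambda\le\frac12$. Then Proposition \ref{prop:top} gives $\lambda^l(I_l+T_l)\le o_N$ for all $l$. This covers everything except the traces of $\partial_y^\beta p$ with $|\beta|=N$. By \eqref{eq:S2}, those are bounded in terms of $T_{N-2}$.
\end{proof}

\subsection{Lower order estimates and normal derivatives of the pressure}
\begin{proposition}\label{prop:pressure}
If $\lambda$ is small enough, then $\tn p_N+\sup\|W\|\le o_N$.
\end{proposition}
\begin{proof}
We first treat derivatives with $i\le1$. Proposition \ref{prop:tangential} covers the orders from $N_0$ to $N$. By the Poincar\'e inequality in $y$, it also covers the lower orders for $p-\bar p$.

For the orders $1\le n+1<N_0$, use \eqref{eq:identity} and Lemma \ref{lem:source} with $m=1$. The part of the shock term that comes from $p-\bar p$ is now harmless. The function $\Delta\phi$ has mean zero, so \eqref{eq:S1} gives $|\bar\psi_n+B\bar\pi_n|_\Sigma\le o_N$. The rest of the shock term is thus $-B\bar\pi_n^2$, up to harmless terms. We conclude that $\sup\|D_n\|+|(\pi_n,\psi_n)|_\Sigma\le o_N$.

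At order zero, \eqref{eq:system} gives
\[
\partial_t\,\tfrac12(Jp^2+\fg W\cdot W)+\nb\cdot(pW)=O(|V||\cR|).
\]
Integrate between two slices, with the weights $\kappa_jc_j$. The contact terms cancel by \eqref{eq:contact}. The integral over the upper slice controls $\|(p,W)\|^2$, because $\tanh\theta\le s<1$ and $F$ is small. Up to harmless terms, the outgoing flux at the shock is $pw-\frac s2(p^2+|W|^2)$. The mean-free parts of $p,w,v$ have negligible traces, by \eqref{eq:shock}, \eqref{eq:S1} and what we have proved. By \eqref{eq:shock}, the means contribute
\[
\Big(B-\frac s2(1+B^2)\Big)\bar p^2=\frac{4(1-s^2)-(1-\mu)^2}{8s}\,\bar p^2 .
\]
The coefficient is positive by \eqref{eq:algebra}. Hence $\sup\|(p,W)\|+|p|_\Sigma\le o_N$.

Finally, \eqref{eq:wave} gives $(1+\vartheta^2)\partial_\perp^2p=p_{rr}-\Delta p+r^{-1}(p_r-\vartheta\partial_\perp p)+\partial\cG$. So for $i\ge2$, the weighted norms of $\partial^\alpha p$ are at most $C_0\lambda^2\tn p_N+o_N$, in the interior and on the shock. For small $\lambda$ the first term is absorbed.
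\end{proof}

\subsection{Estimates for the velocity, the vorticity and the entropy}
\begin{proposition}\label{prop:all}
If $\lambda$ is small enough, then $E_N\le o_N$.
\end{proposition}
\begin{proof}
\emph{Traces.} Derivatives of $\nabla\phi$ that contain $\partial_r$ are controlled by $\phi_t=Ap+\cQ$. The others are controlled by \eqref{eq:S1}. Then \eqref{eq:shock} and $Y=\fg W-(p/s,0)$ show that all derivatives of $W,S,Y,F$ with $i=0$ have negligible traces. On the shock, $\partial_\perp f=\vartheta^{-1}(f_r-f_t/\cosh\theta)$. So for $i\ge1$,
\[
\lambda^\alpha|\partial^\alpha f|_\Sigma\le C_0\lambda^2|f|_N+C|f_t|^\sim_{N-1}+o_N .
\]
Apply this to $W$, $S$ and $Y$, using \eqref{eq:flat}, \eqref{eq:system} and \eqref{eq:Y}, and then to $F$. We obtain $|(W,S,Y,F)|_N\le o_N$.

\emph{Transported quantities.} Lemma \ref{lem:transport} now gives $\sup\|(S,Y)\|_N\le o_N$.

\emph{Velocity.} Put $Y_1=Y-(\fg-I)W$, so that $\sup\|Y_1\|_N\le o_N$ and $W=Y_1-\nb\Phi$. By \eqref{eq:frames}, $\partial_\perp\Phi=\Phi_x+p\tanh\theta$. Hence \eqref{eq:flat} and \eqref{eq:contact} give
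\begin{gather*}
\partial_\perp^2\Phi+\Delta\Phi=\nb\cdot Y_1+p_t+p_x\tanh\theta+\partial_\perp(p\tanh\theta)+\cG,\\
\textstyle\sum_jc_j(\partial_\perp\Phi_j-Y^x_{1,j})=0\quad\text{on }\theta=0 .
\end{gather*}
Recall that $\Phi=0$ on the shock. Apply Lemma \ref{lem:elliptic}, with $z=r\vartheta$, to $\partial_r^n\partial_y^\beta\Phi$ for $n+|\beta|\le N-1$. The commutators involve only derivatives of $\partial_\perp\Phi=Y_1^x-w+p\tanh\theta$, so they are negligible. We obtain $\lambda^\alpha\|\partial^\alpha W\|\le o_N$ whenever $i=0$ and $\beta\ne0$.

Next, $w_x=-\nabla\cdot v-p_t+\cG$ and $v_x-\nabla w=\partial_xY_1^y-\nabla Y_1^x$. Together with \eqref{eq:flat}, these express $\partial_\perp W$ through $\nabla W$ and controlled terms. Replacing $\partial_\perp$ by $\nabla$ gains a factor $C_0\lambda$ in the weighted norms. So all derivatives with $(i,\beta)\ne0$ are negligible. The pure $r$-derivatives follow from $W_r=W_t/\cosh\theta+\vartheta\partial_\perp W$. The undifferentiated $W$ was bounded in Proposition \ref{prop:pressure}.
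\end{proof}

\section{The closing of the bootstrap and the existence up to time $\delta/a$}\label{sec:closing}

Fix $\lambda$. By Proposition \ref{prop:all}, $\bX\ll\varepsilon\K\bX+\K_\varepsilon\mathbf E$. Choose $\varepsilon$ with $\varepsilon\K(0)<1$. Then $(1-\varepsilon\K-\sigma\K_\varepsilon)^{-1}$ is a convergent series with nonnegative coefficients. By Lemma \ref{lem:nonlinear},
\begin{equation}\label{eq:Xineq}
\bX\ll\K\bigg\{a+\frac{\bZ\bX}{1-\K\bZ}+\int_{r_0}^r\Big(\frac{\bX+\sigma\bX_\sigma}{r'^{3/2}}+\frac{(a+\bX+\bX_\sigma)(\bX+\bX_\sigma+\bX\bF_\sigma)}{1-\K\bZ}\Big)dr'\bigg\}.
\end{equation}
From now on $\K$ is one fixed series for which \eqref{eq:Fineq} and \eqref{eq:Xineq} hold.

\subsection{A supersolution}
Let $\sigma_0$ be half the radius of convergence of $\K$. Put
\[
\Lambda(r)=C_1\int_{r_0}^rr'^{-3/2}dr'+\frac{a(r-r_0)}\delta,\qquad \Omega=\sum_{n\ge0}\frac{e^{(n+1)\Lambda(r)}}{(n+1)^3}\Big(\frac\sigma{\sigma_0}\Big)^n,\qquad \Omega_1=\Omega+\sigma\Omega_\sigma .
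\]
Then $\partial_r\Omega=\Lambda'\Omega_1$ and $1\ll\Omega\ll\Omega_1$. Also $\K\Omega\ll C\Omega$ and $\K\Omega_1\ll C\Omega_1$, with $C$ independent of $C_1$ and $\delta$.

For $r\le\delta/a$ we have $\Lambda\le2C_1r_0^{-1/2}+1$. Write $C_*$ for constants that may depend on $C_1$ but not on $\delta$. The sequences $(n+1)^{-2}$ and $(n+1)^{-3}$ dominate their own convolution squares, up to a constant. Therefore
\[
\Omega^2\ll C_*\Omega,\qquad \Omega_1^2\ll C_*\Omega_1,\qquad \Omega_\sigma\ll C_*\Omega_1 .
\]
Insert $\bX^*=aC_1\Omega$ and $\bF^*=\varepsilon_1\Omega$ into the right side of \eqref{eq:Xineq}. If $\varepsilon_1$ and $a$ are small in terms of $C_1$, the result is
\[
\ll Ca\,\Omega+C_*(\varepsilon_1+a)\bX^*+aC_1\int_{r_0}^r(Cr'^{-3/2}+C_*a)\,\Omega_1\,dr' .
\]
Since $a\Omega_1\ll\delta\,\partial_r\Omega$, the right side of \eqref{eq:Fineq} is $\ll C_*(a+\delta)\Omega$. Choose $C_1=4C$, then $\varepsilon_1$ small, then $\delta$ small, and then $a_0$ small. The two right sides are then $\ll\bX^*$ and $\ll\bF^*$. We can also arrange that $\bX\ll\bX^*$ and $\bF\ll\bF^*$ at $r=r_0$.

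\subsection{Proof of Theorem \ref{thm:apriori}}
We claim that $\bX\ll\bX^*$ and $\bF\ll\bF^*$ on $[r_0,r_*]$. Each coefficient is continuous in $r$. So it suffices to show that if the claim holds on $[r_0,r_1]$, then it holds a little further.

For $r$ close to $r_1$, the constant terms of $\bX,\bF$ are at most twice those of $\bX^*,\bF^*$. Hence the bootstrap assumption holds, and so do \eqref{eq:Fineq} and \eqref{eq:Xineq}. The solution is analytic on a compact set, so $\bX$ and $\bF$ converge in some disc, uniformly in $r$. We need no lower bound for its radius.

Let $\mathbf x$ and $\mathbf f$ be the coefficientwise positive parts of $\bX-\bX^*$ and $\bF-\bF^*$, and let $\mathbf h=\mathbf x+\mathbf f$. The right sides of \eqref{eq:Fineq} and \eqref{eq:Xineq} are built from power series with nonnegative coefficients. Subtracting the supersolution gives
\[
\mathbf x\ll\Theta\mathbf h+\Theta_1\mathbf I,\qquad \mathbf f\ll\K(\mathbf x+\mathbf I),\qquad \mathbf I=\int_{r_1}^r(\mathbf h+\mathbf h_\sigma)\,dr' .
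\]
Here $\Theta,\Theta_1$ are convergent series in $\sigma$ with nonnegative coefficients, and $\Theta(0)\le C_*(\varepsilon_1+a)$ is small. Hence $\mathbf h\ll\Theta_2\mathbf I$ for another such series. For $\sigma$ in a small interval $[0,\sigma_1]$, it follows that $\partial_r\mathbf I\le C_2(\mathbf I+\mathbf I_\sigma)$ with some finite $C_2$. Gronwall's inequality along the line $\sigma=\sigma_1-C_2(r-r_1)$ gives $\mathbf I=0$ there. Thus $\mathbf h=0$ for $r$ near $r_1$, which proves the claim. Together with \eqref{eq:Fslow}, the claim gives \eqref{eq:apriori}.\qed

\subsection{Proof of Theorem \ref{thm:main}(1)}
Suppose that the local solution extends analytically to $\{r<r_*\}$, with $r_*\le\delta/a$. By \eqref{eq:apriori} and the Sobolev inequality, the Taylor series of $(V,F)$ in $(r,\vartheta,y)$ have radii bounded below as $r\to r_*$. So $(V,F)$, and with them $\zeta$, extend analytically past $r_*$. The equations and boundary conditions persist by analytic continuation.

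The solution therefore exists for $r\le\delta/a$, a region that contains $t\le\delta/a$. For derivatives of any fixed order,
\begin{equation}\label{eq:pointwise}
|\partial^\alpha V|\lesssim a,\qquad |\partial^\alpha F|\lesssim a(1+t).
\end{equation}
After decreasing $\delta$, we obtain an $S$--$V$--$S$ solution for $T\le\delta/a$. The bounds for the shocks follow from \eqref{eq:shock}.\qed

\section{The growth of the interface}\label{sec:growth}

By Proposition \ref{prop:local}, $V/a$ converges near the corner as $a\to0$. By \eqref{eq:apriori}, the family $V/a$ is bounded in a complex neighborhood of each compact part of the wedges. Vitali's theorem shows that it converges locally uniformly, with all derivatives, to a limit $V^{\rm lin}$. This limit solves the linearized problem with $\phi(0)=\phi^0$. It is bounded, and so are its derivatives.

A hat now denotes the Fourier coefficient at $k\ne0$. Put $\varkappa_j=c_j|k|$ and
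\begin{equation}\label{eq:rate}
\Pi_j=\int_0^\infty e^{-\varkappa_js_jt}\,\hat p^{\rm lin}_j(t,s_jt)\,dt,\qquad
\hat{\mathcal V}(k)=\frac{|k|}{\rho_++\rho_-}\sum_jj\kappa_j\Big(U_j\hat\phi_j^0+\tfrac12(R_j-1)(1-\mu_j)\Pi_j\Big).
\end{equation}
Set $\hat{\mathcal V}(0)=0$.

\begin{proposition}\label{prop:growth}
Estimate \eqref{eq:growth} holds with $\mathcal V$ in place of $|\nabla_y|(\Gamma_1\xi+\Gamma_2\tau)$.
\end{proposition}
\begin{proof}
We test the equations with the harmonic function $e^{-\varkappa x-ik\cdot y}$. By \eqref{eq:pointwise}, $\cR=O(a^2)$ and $M-W=O(a^2(1+t))$. These bounds also hold for $y$-derivatives, so all errors below decrease rapidly in $k$. Put
\[
M^\sharp=\hat M^x+ik\cdot\hat M^y/|k|,\qquad \mathcal I(t)=\int_0^{st}e^{-\varkappa x}M^\sharp\,dx .
\]
From \eqref{eq:Y} and from $\partial_t(Jp)+\nb\cdot W=\cR$, integration by parts gives
\begin{align}
\mathcal I'(t)&=\hat p(t,0)+e^{-\varkappa st}(sM^\sharp-\hat p)(t,st)+O(a^2),\label{eq:I1}\\
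\hat w(t,0)&=\varkappa\mathcal I+\frac d{dt}\int_0^{st}e^{-\varkappa x}\widehat{Jp}\,dx+O\big(ae^{-\varkappa st}+a^2(1+t)\big).\label{eq:I2}
\end{align}
In $\sum_jj\kappa_j\mathcal I_j'$ the pressures at the contact cancel, by \eqref{eq:contact}. For the linear solution, $M^\sharp=B\hat p+U\varkappa\hat\phi$ and $\hat\phi_t=A\hat p$ on the shock. Hence, for that solution,
\[
\int_0^\infty e^{-\varkappa st}(sM^\sharp-\hat p)\,dt=U\hat\phi^0+(sB-1+UA)\Pi=U\hat\phi^0+\tfrac12(R-1)(1-\mu)\Pi .
\]
Integrate \eqref{eq:I1} and use dominated convergence. For some $c'>0$,
\[
\sum_jj\kappa_j\mathcal I_j(t)=a\,\frac{\rho_++\rho_-}{|k|}\,\hat{\mathcal V}+O(ae^{-c't}+a^2t)+a\,o(1).
\]
The term $o(1)$ tends to zero with $a$, uniformly in $t$, even after summation in $k$ with a polynomial weight.

In the time variable $t$, the interface satisfies $\eta_t=jc_jw_j(t,0)$. Therefore
\[
\sum_jj\kappa_j\varkappa_j^{-1}\hat w_j(t,0)=(\rho_++\rho_-)\hat\eta_t/|k| .
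\]
Insert \eqref{eq:I2} and integrate in $t$. The integral under $d/dt$ is $O(a)$, and so is $\eta$ at $t=0$. We get
\[
\hat\eta=at\hat{\mathcal V}+O(a+a^2t^2)+at\,o(1).
\]
Sum over $k\ne0$. Replacing $t$ by $T=t+a\tau(y)$ changes $\eta$ by $O(a^2)$.
\end{proof}

\section{The growth rate and the nonlinear instability}\label{sec:rate}

\subsection{The functional equation}
We compute $\Pi_j$ by the method of \cite{Fraley,Wouchuk}. Here $p$ is a Fourier coefficient of the linear solution. It vanishes at the corner, because $I-\mathcal A$ in \eqref{eq:reflection} is invertible on constants. For $q>0$ put
\[
\mathcal P(q,\theta)=\varkappa\cosh q\int_0^\infty e^{-\varkappa r\sinh q}\,p\,dr,\qquad \Psi(q,\theta)=\int_0^\infty e^{-\varkappa r\sinh q}\,\psi\,dr .
\]
The equations $p_\theta=r\psi$ and $\psi_\theta=\partial_r(rp_r)+r\varkappa^2p$ become $\mathcal P_\theta=-\Psi_q$ and $\Psi_\theta=-\mathcal P_q$. Hence
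\[
\mathcal P+\Psi=2|k|\,\mathsf f(q-\theta),\qquad \mathcal P-\Psi=2|k|\,\mathsf g(q+\theta)
\]
for two functions $\mathsf f$ and $\mathsf g$. On the shock, \eqref{eq:S1} and $\phi_r=A\cosh\theta_s\,p$ give
\[
\Psi+Z(q)\mathcal P=-U\varkappa\hat\phi^0\,\frac{\sinh\theta_s}{\sinh q},\qquad Z(q)=\frac{1+\mu\tanh^2q}{2s\tanh q}>0 .
\]
Since $\Pi=\mathcal P(\theta_s,\theta_s)/\varkappa$, we obtain
\begin{equation}\label{eq:Pi}
\Pi=\frac{2c^{-1}\mathsf g(2\theta_s)-U\hat\phi^0}{1+Z(\theta_s)}
\end{equation}
and
\begin{equation}\label{eq:fg}
\mathsf f(q)=\frac{1-Z(q+\theta_s)}{1+Z(q+\theta_s)}\,\mathsf g(q+2\theta_s)-\frac{cU\hat\phi^0\sinh\theta_s}{(1+Z(q+\theta_s))\sinh(q+\theta_s)} .
\end{equation}

We now regard $\mathsf f_j,\mathsf g_j$ as functions of the common variable $\nu=1/(c_j\sinh q_j)$. At the contact, $\kappa_j(\mathsf f_j+\mathsf g_j)(1+c_j^2\nu^2)^{-1/2}$ does not depend on $j$, and $\sum_jc_j(\mathsf f_j-\mathsf g_j)=0$. So $\mathsf g=\mathcal S(\nu)\mathsf f$. The matrix $\mathcal S(\nu)$ is bounded for $\nu>0$ and holomorphic near $0$, and $\mathcal S(0)$ is an isometry for the weights $\kappa_jc_j$.

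The shift $q\mapsto q+2\theta_s$ becomes a map $\nu\mapsto\nu_j$ that is holomorphic near $0$. Since $e^{-2\theta_s}=\ell_j$, it satisfies $\nu_j=\ell_j\nu+O(\nu^3)$ and $0<\nu_j\le\ell_j\nu$. Thus \eqref{eq:fg} takes the form
\begin{equation}\label{eq:functional}
\mathsf g(\nu)=\mathcal S(\nu)\Big(\varpi_j(\nu)\,\mathsf g_j(\nu_j)+\mathsf h_j(\nu)\,U_j\hat\phi^0_j\Big)_{j=\pm}.
\end{equation}
The coefficients do not depend on $k$ and are holomorphic near $\nu=0$. We have $\varpi_j(0)=\varpi_j$. For $\nu>0$ we have $|\varpi_j(\nu)|\le1$ and $|\mathsf h_j(\nu)|\le c_j^2\nu$.

\subsection{Proof of Theorem \ref{thm:main}(2),(3)}
Consider \eqref{eq:functional} on bounded holomorphic functions in a small disc. The operator acting on $\mathsf g$ on the right side is compact, and it depends analytically on the background. The homogeneous equation has no nonzero formal power series solution, since its lowest coefficient would be fixed by a matrix of norm at most $\varpi\ell^n<1$. By the Fredholm alternative there is a unique holomorphic solution. It is linear in $\hat\phi^0_\pm$ and analytic in the parameters.

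This solution is our $\mathsf g$. Indeed, integration by parts in the Laplace integrals shows that $\mathsf g$ has an asymptotic power series at $\nu=0$. That series is a formal solution, so the difference of the two solutions is $O(\nu^n)$ for every $n$. The difference solves the homogeneous equation. For large $n$, the operator has norm $O(\ell^n)<1$ for the weighted norm $\sup\nu^{-n}|\cdot|$. So the difference vanishes.

The value of $\mathsf g$ at any $\nu>0$ follows from finitely many applications of \eqref{eq:functional}. By \eqref{eq:Pi}, $\Pi_j$ is therefore a linear combination of $\hat\phi^0_\pm$, with coefficients that are independent of $k$ and analytic in the parameters. By \eqref{eq:rate} and \eqref{eq:corner}, $\mathcal V=|\nabla_y|(\Gamma_1\xi+\Gamma_2\tau)$ with analytic $\Gamma_1,\Gamma_2$. Proposition \ref{prop:growth} now gives (2).

For weak shocks, $\ell\to0$, while $U_j$ and $R_j-1$ are $O(\varepsilon)$. The quantity $\sup_{\nu>0}|\mathsf g|/\nu$ is finite, because $|p|\lesssim\min(r,1)$ and $\psi$ is bounded. By \eqref{eq:functional} it is $\lesssim\sum_jU_j|\hat\phi_j^0|$. Hence $\Pi_j=O(\varepsilon|\hat\phi^0|)$, and the terms with $\Pi_j$ in \eqref{eq:rate} contribute $O(\varepsilon^3)$. Finally
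\[
j\kappa_jU_j\phi_j^0=\rho_jc_jU_j\,\xi-j(P_*-P_j)\,\tau,
\]
which gives \eqref{eq:weak}.\qed

\subsection{Proofs of Theorems \ref{thm:RM} and \ref{thm:Riemann}}
Suppose that $\mathcal V\neq0$. It has mean zero, so its oscillation is positive. For $T_1\le T\le\delta_1/a$, the right side of \eqref{eq:growth} with $m=0$ is at most $\big(C(T_1^{-1}+\delta_1)+\epsilon_0(a)\big)aT$. Taking $T_1$ large and $\delta_1$, $a$ small gives \eqref{eq:instab}.

In the Richtmyer--Meshkov problem, $\mathcal V=\Gamma|\nabla_y|h$ by \eqref{eq:RMdata}. This proves part (1) of Theorem \ref{thm:RM}. Moreover $c_+U_+=u_*$, $c_-U_-=u_1-u_*$ and $P_--P_+=P_1-P_0=\varrho_1\omega u_1$. As $P_1\to P_0$, the quantities $\varepsilon$, $u_1$, $u_*$ and $\rho_--\varrho_1$ are $O(P_1-P_0)$. So \eqref{eq:weak} gives
\[
(\rho_++\rho_-)\Gamma=\rho_+u_*+\rho_-(u_1-u_*)-\rho_-u_1+O\big((P_1-P_0)^2\big),
\]
which is part (2). The velocity $u_*$ is comparable to $P_1-P_0$. Hence $\Gamma>0$ for a large fixed $\varrho_2$ and a weak incident shock. The parameter set in part (3) is the region above a graph, so it is connected. The analytic function $\Gamma$ does not vanish identically on it, and part (3) follows.

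In the corrugated Riemann problem, $\mathcal V=\Gamma_1|\nabla_y|\xi$. For weak shocks $U_j$ is comparable to $1-\mu_j$, so \eqref{eq:weak} gives $\Gamma_1>0$. Since $\Gamma_1$ is analytic on the connected set of background solutions, Theorem \ref{thm:Riemann} follows.\qed

\begin{thebibliography}{99}

\bibitem{Alinhac} S. Alinhac, \textit{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989), 173--230.

\bibitem{BT} A. Blokhin and Y. Trakhinin, \textit{Stability of strong discontinuities in fluids and MHD}, Handbook of Mathematical Fluid Dynamics, Vol. I, North-Holland, 2002, 545--652.

\bibitem{BK} M. G. Briscoe and A. A. Kovitz, \textit{Experimental and theoretical study of the stability of plane shock waves reflected normally from perturbed flat walls}, J. Fluid Mech. 31 (1968), 529--546.

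\bibitem{Brouillette} M. Brouillette, \textit{The Richtmyer--Meshkov instability}, Annu. Rev. Fluid Mech. 34 (2002), 445--468.

\bibitem{ChenLi} S. Chen and D. Li, \textit{Cauchy problem with general discontinuous initial data along a smooth curve for 2-d Euler system}, J. Differential Equations 257 (2014), 1939--1988.

\bibitem{CS} J.-F. Coulombel and P. Secchi, \textit{Nonlinear compressible vortex sheets in two space dimensions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 41 (2008), 85--139.

\bibitem{DR} M. Dafermos and I. Rodnianski, \textit{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009), 859--919.

\bibitem{Fraley} G. Fraley, \textit{Rayleigh--Taylor stability for a normal shock wave--density discontinuity interaction}, Phys. Fluids 29 (1986), 376--386.

\bibitem{GT} Y. Guo and I. Tice, \textit{Compressible, inviscid Rayleigh--Taylor instability}, Indiana Univ. Math. J. 60 (2011), 677--712.

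\bibitem{Harabetian} E. Harabetian, \textit{A convergent series expansion for hyperbolic systems of conservation laws}, Trans. Amer. Math. Soc. 294 (1986), 383--424.

\bibitem{Higdon} R. L. Higdon, \textit{Absorbing boundary conditions for difference approximations to the multi-dimensional wave equation}, Math. Comp. 47 (1986), 437--459.

\bibitem{HG} H. J. Hwang and Y. Guo, \textit{On the dynamical Rayleigh--Taylor instability}, Arch. Ration. Mech. Anal. 167 (2003), 235--253.

\bibitem{JiaLuo} J. Jia and T. Luo, \textit{Multi-dimensional structural stability of mixed Riemann configurations containing centered rarefaction waves and surfaces of discontinuities of gas dynamics}, arXiv:2603.14696.

\bibitem{LuoYu} T.-W. Luo and P. Yu, \textit{On the stability of multi-dimensional rarefaction waves I, II}, Ann. of Math. (2) 202 (2025), 631--752 and 753--855.

\bibitem{Majda} A. Majda, \textit{The stability of multidimensional shock fronts} and \textit{The existence of multidimensional shock fronts}, Mem. Amer. Math. Soc. 41 (1983), no. 275, and 43 (1983), no. 281.

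\bibitem{Meshkov} E. E. Meshkov, \textit{Instability of the interface of two gases accelerated by a shock wave}, Fluid Dynamics 4 (1969), 101--104.

\bibitem{Mikaelian} K. O. Mikaelian, \textit{Freeze-out and the effect of compressibility in the Richtmyer--Meshkov instability}, Phys. Fluids 6 (1994), 356--368.

\bibitem{Nagumo} M. Nagumo, \textit{\"Uber das Anfangswertproblem partieller Differentialgleichungen}, Japan. J. Math. 18 (1942), 41--47.

\bibitem{Richtmyer} R. D. Richtmyer, \textit{Taylor instability in shock acceleration of compressible fluids}, Comm. Pure Appl. Math. 13 (1960), 297--319.

\bibitem{Schochet} S. Schochet, \textit{The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit}, Comm. Math. Phys. 104 (1986), 49--75.

\bibitem{Wouchuk} J. G. Wouchuk, \textit{Growth rate of the linear Richtmyer--Meshkov instability when a shock is reflected}, Phys. Rev. E 63 (2001), 056303.

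\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch, \textit{Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability}, Comm. Math. Phys. 80 (1981), 485--516.

\bibitem{Zaidel} P. M. Zaidel', \textit{Shock wave from a slightly curved piston}, J. Appl. Math. Mech. 24 (1960), 316--327.

\end{thebibliography}
\end{document}
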